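\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\def\N{{\mathbb N}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\fp{{\mathfrak p}}
\def\fq{{\mathfrak q}}
\def\fb{{\mathfrak b}}
\def\CD{{\mathcal D}}
\def\CL{{\mathcal L}}
\def\CR{{\mathcal R}}

\begin{document}

\title[Elimination in ordered differential fields]
{Elimination Theory in Real Differential Algebra:\\
Differential Inequalities and the Complexity of\\
Closed Ordered Differential Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
In this paper, an elementary quantifier elimination algorithm is
given for closed ordered differential fields with any finite number
of commuting derivations. Its running time is triply exponential in
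general, doubly exponential for one derivation, and singly
exponential when the numbers of derivations and of quantifier blocks
are fixed. It is proved that three exponentials are necessary when
the number of derivations is part of the input. As an application,
for a fixed number of independent variables, one can decide in
singly exponential time whether a system of polynomial partial
differential equations and inequalities has a real analytic solution
on some open set.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Real differential algebra treats systems of differential equations
and inequalities by the methods of real algebraic geometry. The role
of the real closed fields is played by the closed ordered
differential fields. Singer introduced these fields for one
derivation, proved that their theory eliminates quantifiers, and
related it to real analytic solutions \cite{singer}. The theory was
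extended to $m$ commuting derivations by Rivi\`ere \cite{riviere},
and in a more general framework by Tressl \cite{tressl}.

For real closed fields the cost of elimination is well understood.
It is singly exponential for a fixed number of quantifier blocks
\cite{bpr}, and doubly exponential growth is unavoidable in general
\cite{dh}. Much less is known in the presence of derivations. For one
derivation and no order, Grigoriev gave an elementary algorithm
\cite{grigoriev}. For several derivations, one must first know how far
a system has to be prolonged before all integrability conditions
appear. Pierce proved that there is a uniform bound \cite{pierce}.
The explicit bound of Gustavson and Le\'on S\'anchez \cite{gls} grows
like the Ackermann function of $m$. Li, Ovchinnikov, Pogudin and
Scanlon gave a general method for deriving computable bounds from
differential algorithms \cite{lops}. For the ordered theory we know
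of no published elementary bound, and of no primitive recursive bound
uniform in $m$, even for existential sentences.

In this paper, we show that the ordered theory is elementary. We will
prove

\begin{theorem}\label{th-main1}
There are an absolute constant $C$ and an algorithm with the
following property. Let $\Phi$ be a prenex formula of ordered fields
with $m$ commuting derivations, having length $s$, $n$ variables,
order at most $r\ge1$, and $q\ge1$ quantifier blocks. Put
\[ W=(3nr)^{(C(m+1)!)^q}. \]
In at most $s^W$ bit operations, the algorithm computes a
quantifier-free formula of order at most $W$ which is equivalent to
$\Phi$ in every closed ordered differential field. If $m=1$, one may
take $W=(3nr)^{Cq^2}$.
\end{theorem}

Thus the time is at most triply exponential in $m$ and the size of the
input. For fixed $m$ and $q$, it is $s^{(3nr)^{O(1)}}$. The case of
one existential block has the following analytic meaning.

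\begin{theorem}\label{th-main2}
Let $\varphi$ be a Boolean combination of polynomial equations and
inequalities, with integer coefficients, in the coordinates of $\R^m$
and the partial derivatives of order at most $r\ge1$ of $n$ unknown
functions. Let $s$ be its length. Then $\varphi$ has a real analytic
solution on some nonempty open subset of $\R^m$ if and only if it has
a $C^\infty$ solution on some such subset. For fixed $m$, this can be
decided in $s^{(3nr)^{O(1)}}$ bit operations.
\end{theorem}

It matters that the open set is not prescribed. The existence of
power series solutions at a given point is undecidable for partial
differential systems \cite{dl}.

We also show that the number of exponentials in
Theorem~\ref{th-main1} cannot be lowered.

\begin{theorem}\label{th-main3}
For each $m\ge1$ there is a formula in $m$ derivations, of length
polynomial in $m$ and with one free variable, such that every
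quantifier-free formula equivalent to it in closed ordered
differential fields has length at least $2^{2^{2^{m-1}}}$.
\end{theorem}

The main difficulty is to find, at singly exponential cost, a
subvariety of jet space which is compatible with the derivations and
has enough real points. A complex solution variety may have too few
real points. Passing repeatedly to real loci and singular loci
compounds the degrees. Binyamini met a related problem when counting
the solutions of ordinary equations in a differentially closed field.
He improved the doubly exponential bound of Hrushovski and Pillay
\cite{hp} by working with limits of complete intersections and of their
tangent spaces \cite{binyamini}. We use limits of the same kind. To
keep their real dimension from collapsing, we take a longest sequence
of test polynomials with independent infinitesimal values near a
solution. We show that the corresponding real level set cannot fold
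back near that solution, and that its limit is compatible with the
derivations.

As a prerequisite, we prove a realization theorem for differential
kernels which preserves orderings and whose bound is polynomial in $n$
and $r$. Its proof uses linear combinations whose coefficients are
differential indeterminates, together with a count of differential
transcendence degrees. Gao, Li and Yuan used this technique for
generic hypersurface sections \cite{gly}. Here the linear combinations
are formed from the derivations.

Section~2 fixes the notation and states the known results that we
use. The realization theorem is proved in Section~3. In Section~4, we
obtain a criterion for solvability which involves no differential
quantifiers. Theorems~\ref{th-main1} and~\ref{th-main2} are proved in
Section~5, and Theorem~\ref{th-main3} in Section~6. Section~7 lists
some remaining problems.

\section{Preliminaries}

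\subsection{Ordered differential fields}
All fields have characteristic zero. A $\Delta$-field is a field with
commuting derivations $\delta_1,\ldots,\delta_m$. For $\theta\in\N^m$,
we write $\delta^\theta=\delta_1^{\theta_1}\cdots\delta_m^{\theta_m}$
and $|\theta|=\sum\theta_i$. The unit vectors are $e_1,\ldots,e_m$. If
$\fp$ is a prime ideal of a ring $A$, then $\kappa(\fp)$ is the
fraction field of $A/\fp$.

An {\em ordered $\Delta$-field} is a $\Delta$-field with a field
ordering. No relation between the ordering and the derivations is
assumed. It is {\em closed} if every finite system of differential
equations and inequalities over it which has a solution in an ordered
$\Delta$-field extension already has a solution in it. Every ordered
$\Delta$-field has a closed extension, and closed ordered
$\Delta$-fields are real closed.

The atoms of our formulas are $f=0$ and $f>0$, where $f$ is a
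differential polynomial over $\Z$. Polynomials are written as sums of
monomials, with coefficients in binary and powers written as products.
So the length of a formula bounds the sum of its degrees.

\subsection{Real elimination and analytic solutions}
We use the basic facts about semialgebraic sets over real closed
fields \cite{bcr}, and the following two results.

\begin{theorem}[\cite{bpr}]\label{th-bpr}
Consider a prenex formula of ordered fields with at most three
quantifier blocks, $\nu\ge2$ variables and length $L$. A
quantifier-free formula equivalent to it in all real closed fields can
be computed in $L^{\nu^{O(1)}}$ bit operations.
\end{theorem}

\begin{theorem}[Riquier; see {\cite[Chapters VIII and IX]{ritt}}]
\label{th-riquier}
Rank the derivatives $\delta^\theta y_j$ lexicographically by
$(|\theta|,j,\theta)$. Let $P\subset\Q\{y\}$ be a prime differential
ideal with a characteristic set of order at most $k$. Consider a real
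$k$-jet which annuls the elements of $P$ of order at most $k$, and
annuls no initial or separant of the characteristic set. Then it is
the $k$-jet at the origin of a real analytic zero of $P$.
\end{theorem}

The zero is obtained by giving the value $0$ to the parametric
derivatives of order greater than $k$. The other Taylor coefficients
are then determined rationally, so they are real.

\subsection{A property of monomial valuations}

\begin{lemma}\label{lm-val}
Let $K$ be a $\Delta$-field and $v$ a valuation, trivial on $K$, of an
algebraic extension $F$ of $K(\tau_1,\ldots,\tau_N)$. Suppose that the
$v(\tau_j)$ are linearly independent over $\Q$. Let $D$ be either the
derivation of $F$ which extends $\delta_i$ and kills all the $\tau_j$,
or the $K$-derivation $\tau_j\,\partial/\partial\tau_j$. Then
$v(Df)\ge v(f)$ for all $f\in F$.
\end{lemma}

\begin{proof}
Distinct monomials in $\tau$ have distinct values. So the $\tau_j$ are
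algebraically independent, and $\tau_j\mapsto X^{v(\tau_j)}$ embeds the
valued field $K(\tau)$ in the Hahn field $K^{\rm alg}((X^\Gamma))$,
where $\Gamma=\sum\Q v(\tau_j)$. The Hahn field is algebraically
closed, and the extensions of a valuation to an algebraic closure are
conjugate. Hence this embedding extends to the valued field $F$.

On the Hahn field, apply $\delta_i$ to the coefficients in the first
case. In the second case, multiply each $X^\gamma$ by the coefficient
of $v(\tau_j)$ in $\gamma$. The resulting derivation does not decrease
values. It agrees with $D$ on $K(\tau)$, and therefore on $F$.
\end{proof}

\section{Realization of differential kernels over ordered fields}

Let $K$ be a $\Delta$-field, $R=K\{y_1,\ldots,y_n\}$, and $R_k$ the
subring of polynomials of order at most $k$. A {\em kernel of length
$k$} is a prime ideal $\fp\subset R_k$ such that
$\delta_i(\fp\cap R_{k-1})\subset\fp$ for all $i$. For $r\ge1$, define
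\[ T_1=r,\qquad T_{i+1}=(n+2)T_i^{\,i}. \]
Then $T_m=(n+2)^ar^{(m-1)!}$ with $a=(m-1)!\sum_{i=1}^{m-1}1/i!$, so
\begin{equation}\label{eq-T}
 r\le T_m\le(3nr)^{2(m-1)!}.
\end{equation}
This section is devoted to the following result.

\begin{theorem}\label{th-kernel}
Let $\fp$ be a kernel of length at least $T_m$. There is a prime
differential ideal $P\subset R$ with $P\cap R_r=\fp\cap R_r$ such that
$\kappa(P)$ embeds, over $\kappa(\fp\cap R_r)$, in a purely
transcendental extension of $\kappa(\fp)$. In particular, for every
ordering of $\kappa(\fp)$ there is an ordering of $\kappa(P)$ giving the
same signs to the elements of $R_r$.
\end{theorem}

\subsection{Generic derivations}
Take indeterminates $c_{i,\alpha}$ for $1\le i\le m$ and
$0\ne\alpha\in\N^m$. Regard $\N^j$ as the set of multi-indices
supported on the first $j$ coordinates, and put
$K_j=K(c_{i,\alpha}:0\ne\alpha\in\N^j)$. On $K_m\otimes_KR$, define
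derivations $\partial_1,\ldots,\partial_m$ by
\[ \partial_ac_{i,\alpha}=c_{i,\alpha+e_a},\qquad
   \partial_af=\sum_ic_{i,e_a}\delta_if\quad(f\in R). \]
They commute, as these formulas are the chain rule for a generic change
of the independent variables. Let
\[ R^j_l=K_j[\partial^\alpha\delta^\theta y:\ \alpha\in\N^j,\
   |\theta|\le l]\subset K_j\otimes_KR. \]
For a $K_j$-subspace $V$ of $K_j\otimes_KR$ and $j'\ge j$, let
$K_{j'}V$ be its $K_{j'}$-span. This extension of scalars commutes
with intersections. It preserves primality, because $K_{j'}/K_j$ is
purely transcendental. For $a>j$, we have
$\partial_aR^j_l\subset K_mR^j_{l+1}$.

\begin{definition}
A {\em $j$-kernel of length $k$} is a prime ideal $\fp\subset R^j_k$
which is stable under $\partial_1,\ldots,\partial_j$ and satisfies
$\partial_a(\fp\cap R^j_{k-1})\subset K_m\fp$ for all $a>j$.
\end{definition}

A kernel is a $0$-kernel. We will increase $j$ one step at a time.
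Fix $j<m$ and a $j$-kernel $\fp$ of length $k$, and write
$\partial=\partial_{j+1}$. For $0\le l<k$, put
\[ A_l=K_{j+1}R^j_l,\qquad B_l=A_l[\partial A_l]\subset K_{j+1}R^j_{l+1},
   \qquad \fb_l=K_{j+1}\fp\cap B_l. \]

\begin{lemma}\label{lm-coord}
Consider the elements $\partial^i\partial^\alpha\delta^\theta y_b$,
where $i\ge0$, $\alpha\in\N^j$, $1\le b\le n$, $|\theta|\le l$, and
$\delta^\theta$ involves only $\delta_{j+2},\ldots,\delta_m$. They are
algebraically independent over $K_{j+1}$ and generate $R^{j+1}_l$.
Those with $i+|\theta|\le l$ generate $A_l$, and those with
$i+|\theta|\le l+1$ generate $B_l$.
\end{lemma}

\begin{proof}
The symbols of
$\partial_1,\ldots,\partial_{j+1},\delta_{j+2},\ldots,\delta_m$ are $m$
independent linear forms over $K_{j+1}$. Hence, for every $d$, the
$\partial^\beta\delta^\theta y_b$ with $\beta\in\N^{j+1}$,
$\delta^\theta$ involving only $\delta_{j+2},\ldots,\delta_m$, and
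$|\beta|+|\theta|\le d$ are a basis of the linear forms of order at most
$d$. This gives the independence. For the generators, take $d=l$ and
apply the operators $\partial^\alpha$ with $\alpha\in\N^{j+1}$ or
$\alpha\in\N^j$. The assertion on $B_l$ follows from that on $A_l$.
\end{proof}

Let $[\fb_l]$ be the ideal of $R^{j+1}_l$ generated by all
$\partial^i\fb_l$, and let
\[ Q_l=\{f\in R^{j+1}_l:\ gf\in[\fb_l]\text{ for some }
   g\in B_l\setminus\fb_l\}. \]
This ideal is stable under $\partial_1,\ldots,\partial_{j+1}$, since
$[\fb_l]$ is. The next lemma is the classical realization of an
ordinary kernel (compare \cite{lando}), in the form that we need.

\begin{lemma}\label{lm-real}
The localization $U_l$ of $R^{j+1}_l/[\fb_l]$ at $B_l\setminus\fb_l$ is
a polynomial ring over $\kappa(\fb_l)$. Consequently, $Q_l$ is prime,
$Q_l\cap B_l=\fb_l$, and $\kappa(Q_l)$ is purely transcendental over
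$\kappa(\fb_l)$.
\end{lemma}

\begin{proof}
Let $E=\kappa(\fb_l\cap A_l)\subset E'=\kappa(\fb_l)$. By the kernel
condition, $\partial$ induces a derivation $E\to E'$. Choose a
transcendence basis $(x_\iota)$ of $E'/E$, possibly infinite, and form
the polynomial ring $U'=E'[x_\iota^{(i)}:i\ge1]$. The derivation extends
uniquely to $U'$ so that $\partial^ix_\iota=x_\iota^{(i)}$.

By Lemma~\ref{lm-coord}, the map $B_l\to E'$ extends to a
$\partial$-homomorphism $R^{j+1}_l\to U'$, which induces $U_l\to U'$.
Conversely, extend the natural map $E'\to U_l$ to $U'$ by
$x_\iota^{(i)}\mapsto\partial^ix_\iota$. This map commutes with
$\partial$ on the field generated by $E$ and the $x_\iota$, hence on its
algebraic extension $E'$, and hence on $U'$. Both rings are generated
by $E'$ under $\partial$, so the two maps are mutually inverse.
\end{proof}

\begin{lemma}\label{lm-chain}
If $l+1<k$, then $Q_l\subset Q_{l+1}$, and
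$\partial_aQ_l\subset K_mQ_{l+1}$ for all $a>j+1$.
\end{lemma}

\begin{proof}
The first inclusion holds because $\fb_{l+1}\cap B_l=\fb_l$. Since
$\partial_a$ commutes with $\partial$, we have
$\partial_aB_l\subset K_mB_{l+1}$. The kernel condition now gives
\[ \partial_a\fb_l\subset K_m\fp\cap K_mB_{l+1}=K_m\fb_{l+1}. \]
Thus $\partial_a[\fb_l]\subset K_mQ_{l+1}$. If $gf\in[\fb_l]$ with
$g\in B_l\setminus\fb_l$, then
$g\,\partial_af=\partial_a(gf)-f\,\partial_ag$ lies in the prime ideal
$K_mQ_{l+1}$, which does not contain $g$.
\end{proof}

\subsection{Proof of the realization theorem}
The following lemma is the key step. It shows that the chain of ideals
$Q_l$ need only be followed until a differential dimension repeats.

\begin{lemma}\label{lm-step}
Let $j\le m-2$, $k'\ge1$ and $k\ge(n+2)(k')^{m-j-1}$. There is a
$(j+1)$-kernel $\fq$ of length $k'$ with
$\fq\cap R^j_{k'}=\fp\cap R^j_{k'}$ such that $\kappa(\fq)$ embeds, over
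$\kappa(\fp\cap R^j_{k'})$, in a purely transcendental extension of
$\kappa(\fp)$.
\end{lemma}

\begin{proof}
In this proof, ``differential'' refers to
$\partial_1,\ldots,\partial_{j+1}$. By Lemma~\ref{lm-coord}, the ring
$S=R^{j+1}_{k'-1}$ is a differential polynomial ring over $K_{j+1}$ in
$n'\le n(k')^{m-j-1}$ indeterminates. Note that $k'+n'<k$. For
$k'-1\le l\le k'+n'$, let $d_l$ be the differential transcendence
degree of $\kappa(Q_l\cap S)$ over $K_{j+1}$. These $n'+2$ integers are
nonincreasing and lie in $[0,n']$. Choose $l$ with $d_l=d_{l+1}$, and
put
\[ \fq=Q_{l+1}\cap R^{j+1}_{k'}. \]
The statements on $\fq\cap R^j_{k'}$ and $\kappa(\fq)$ follow from
Lemma~\ref{lm-real}, because $\kappa(\fb_{l+1})$ lies in the purely
transcendental extension $\kappa(K_{j+1}\fp)$ of $\kappa(\fp)$. It
remains to prove that $\partial_ag\in K_mQ_{l+1}$ for
$g\in Q_{l+1}\cap S$ and $a>j+1$.

Let $M_0=\kappa(Q_{l+1})\subset M=\kappa(K_mQ_{l+1})$. Denote images in
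$M$ by a bar, and put $\omega=\overline{\partial_ag}$. The elements
$c_{1,e_a},\ldots,c_{m,e_a}$ are differential indeterminates over
$M_0$. By the definition of $\partial_a$,
\begin{equation}\label{eq-linear}
 \omega=\sum_i\sum_{\alpha\in\N^{j+1}}
 \omega_{i,\alpha}\,\partial^\alpha c_{i,e_a},
 \qquad \omega_{i,\alpha}\in M_0 .
\end{equation}

We claim that $\omega$ is differentially algebraic over $M_0$. Choose a
tuple $z$ of $d_l$ elements of $S$ which are differentially
independent modulo $Q_{l+1}$. The tuple $(z,g)$ is differentially
dependent modulo $Q_l$. So there is a relation
\begin{equation}\label{eq-rel}
 \sum_\mu f_\mu(z)\,\mu(g)\in Q_l,
\end{equation}
where $\mu$ runs over a nonempty finite set of differential monomials
and the $f_\mu$ are nonzero differential polynomials over $K_{j+1}$.

By Lemma~\ref{lm-chain} and the equality $Q_{l+1}\cap B_l=\fb_l$, the
rule $f\mapsto\bar f+\varepsilon\,\overline{\partial_af}$ defines a ring
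homomorphism $U_l\to M[\varepsilon]/(\varepsilon^2)$. A polynomial ring
over a field of characteristic zero is formally smooth over $\Q$. So,
by Lemma~\ref{lm-real}, this map lifts to a ring homomorphism
$U_l\to M[[\varepsilon]]$. The lift sends $f_\mu(z)$ to
$\overline{f_\mu(z)}+O(\varepsilon)$. For $\alpha\in\N^{j+1}$, it sends
$\partial^\alpha g$ to
$\varepsilon\,\partial^\alpha\omega+O(\varepsilon^2)$. Let $e$ be the
least degree of a monomial $\mu$ in \eqref{eq-rel}. Taking the
coefficient of $\varepsilon^e$ gives
\[ \sum_{\deg\mu=e}\overline{f_\mu(z)}\,\mu(\omega)=0. \]
The coefficients are nonzero elements of $M_0$ by the choice of $z$.
This proves the claim.

A nonzero form \eqref{eq-linear} is differentially transcendental over
$M_0$, since its derivatives are linear forms with distinct leaders.
Therefore $\omega=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th-kernel}]
Truncate $\fp$ to length $T_m$. By Lemma~\ref{lm-step}, we obtain in
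turn a $j$-kernel of length $T_{m-j}$ for $j=1,\ldots,m-1$. Apply
Lemma~\ref{lm-real} to the last kernel with $l=r-1$. By
Lemma~\ref{lm-coord}, $R^m_{r-1}=K_m\otimes_KR$ and
$B_{r-1}\supset R_r$. Put $P=Q_{r-1}\cap R$. Since the matrix
$(c_{i,e_a})$ is invertible and $Q_{r-1}$ is stable under all
$\partial_a$, the ideal $P$ is stable under all $\delta_i$. No step has
changed the intersection with $R_r$, and the field embeddings can be
composed. Finally, orderings extend to purely transcendental
extensions.
\end{proof}

\section{A criterion for the solvability of differential inequalities}

In this section, $K$ is a closed ordered $\Delta$-field and
$\varphi(u,y)$ is a quantifier-free formula of order at most $r\ge1$,
with parameters $u$ and unknowns $y=(y_1,\ldots,y_n)$. We will express
the condition $\exists y\,\varphi(u,y)$ by a formula of ordered fields
in finitely many derivatives of $u$. The following example shows that
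one cannot simply differentiate $T_m$ times and look for a real point.

\begin{example}
Let $m=1$. The system $y_1'=1$, $y_2^2+y_1^{2d}=0$ has a complex
solution, but no solution in an ordered differential field. Its
derivatives of order less than $2d$ have a common real zero, namely the
jet of $(y_1,y_2)=(t,0)$ at $t=0$.
\end{example}

\subsection{Test sequences}
Let $x=(x_1,\ldots,x_N)$ list the derivatives of $y$ of order at most
$T_m$, and let $p$ list those of order $T_m+1$. Each $\delta_ix_j$ is
one of the variables $x,p$, which we denote by $\ell_{ij}(x,p)$. For
$f\in\Z\{u\}[x]$, the polynomial $\delta_if\in\Z\{u\}[x,p]$ has degree
at most one in $p$. We also regard $\varphi$ as a condition on $x$.

Let $h=(h_1,\ldots,h_c)$ be a column of elements of $\Z\{u\}[x]$. For
$I\subset\{1,\ldots,N\}$ with $|I|=c$, put
$J_I=\det(\partial h/\partial x_I)$. Let $M_I$ be the augmented matrix
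of the following linear system in $p$:
\begin{equation}\label{eq-sys}
 \operatorname{adj}(\partial h/\partial x_I)\,\delta_ih=0\qquad
 (i=1,\ldots,m).
\end{equation}
For $c=0$, we take $J_\emptyset=1$ and the empty system.

\begin{definition}
The set $\CD(h)$ consists of the polynomials occurring in $\varphi$,
all the $J_I$, and all minors of all the $M_I$. We call $h$ a {\em test
sequence} if $h_i\in\CD(h_1,\ldots,h_{i-1})$ for every $i$.
\end{definition}

Test sequences depend only on $\varphi$. When a value $a$ of $u$ in $K$
is given, we tacitly substitute it in all these polynomials. For a
given $I$, we write $z=(x_j)_{j\notin I}$.

\subsection{Limits of real level sets}

\begin{lemma}\label{lm-limit}
Suppose that $\varphi(a,b)$ holds in $K$. Then there are a test sequence
$h$ of length $c\le N$, a set $I$ of $c$ indices, and a point
$(\bar x,\bar p)$ in an ordered field extension of $K$ with the
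following properties.
\begin{enumerate}
\item The coordinates of $\bar z$ are algebraically independent over $K$.
\item $\varphi(a,\bar x)$ holds.
\item If $f\in K[x]$ and $f(\bar x)=0$, then
$(\delta_if)(\bar x,\bar p)=0$ for all $i$.
\item Let $l\in I$. If $\sum_\alpha\psi_\alpha(x_l,z)h^\alpha=0$ in
$K[x]$ and the $\psi_\alpha\in K[x_l,z]$ are not all zero, then some
nonzero $\psi_\alpha$ vanishes at $\bar x$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $(\beta,\pi)$ be the value of $(x,p)$ at $b$. Take a
$|K|^+$-saturated real closed field $\CR\supset K$, and let $v$ be the
valuation whose ring is the convex hull of $K$. Call $\xi\in\CR^N$
{\em near} if $v(\xi_j-\beta_j)>0$ for all $j$.

\smallskip\noindent{\em Step 1. The choice of $h$.}
Consider the test sequences $h$ for which there is a near point $\xi$
such that the $t_i=h_i(\xi)$ are nonzero and the $v(t_i)$ are linearly
independent over $\Q$. The empty sequence is one of them. The $t_i$ are
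algebraically independent over $K$, so the length $c$ of $h$ is at most
$N$. Choose $h$ and $\xi$ with $c$ maximal, and put
$\Gamma_0=\sum\Q v(t_i)$. By maximality,
\begin{equation}\label{eq-max}
 v(f(\eta))\in\Gamma_0\cup\{\infty\}\quad
 \text{if }f\in\CD(h),\ \eta\text{ is near, and }h(\eta)=t.
\end{equation}
This has the following consequence.
\begin{itemize}
\item[$(*)$] If $f\in\CD(h)$, then $v(f)$ is constant along every
continuous semialgebraic path of near points in the level set $h=t$.
\end{itemize}
Indeed, the image of such a path under $|f|$ is an interval. If $v(f)$
took two values, possibly including $\infty$, it would take all values
between them. By saturation, one of these lies outside the countable
set $\Gamma_0$, contrary to \eqref{eq-max}.

\smallskip\noindent{\em Step 2. Moving along the level set.}
Since the $t_i$ are algebraically independent, $\partial h/\partial x$
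has rank $c$ at $\xi$. Choose $I$ with $v(J_I(\xi))$ minimal. By
saturation, there are $\rho_j\in\CR$ $(j\notin I)$ whose values are
positive and linearly independent over $\Q$, and such that every
element of $\Gamma_1=\sum\Q v(\rho_j)$ is smaller than every positive
element of $\Gamma_0$. We claim that there is a near point $\eta$ with
\begin{equation}\label{eq-eta}
\begin{gathered}
 h(\eta)=t,\qquad \eta_j=\beta_j+\rho_j\quad(j\notin I),\\
 J_I(\eta)\ne0,\qquad
 v\big(J_{I'}(\eta)/J_I(\eta)\big)\ge0\quad\text{for all }I'.
\end{gathered}
\end{equation}

Let $\sigma:[0,1]\to\CR^{N-c}$ be the segment from
$(\xi_j)_{j\notin I}$ to $(\beta_j+\rho_j)_{j\notin I}$. Choose
$\lambda>0$ with $v(\lambda)>0$ and $\|\sigma'\|_\infty\le\lambda^2$.
By the implicit function theorem, the projection to $[0,1]$ of
\[ \{(\tau,x):\ h(x)=t,\ z=\sigma(\tau),\ J_I(x)\ne0\} \]
is a local homeomorphism. Hence the semialgebraically connected
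component of $(0,\xi)$ in this set is the graph of a differentiable
semialgebraic map $\gamma$ on a relatively open subinterval $Y$ of
$[0,1]$. Put $\mu=\max_{I'}|J_{I'}(\gamma)/J_I(\gamma)|$. Cramer's rule
gives $\|\gamma'\|_\infty\le N\mu\lambda^2$.

We have $v(\mu(0))\ge0$, so $\mu(0)<\lambda^{-1}$. Suppose that $\mu$
first takes the value $\lambda^{-1}$ at $\tau$. Then
$\|\gamma'\|_\infty\le N\lambda$ on $[0,\tau]$, so $\gamma([0,\tau])$
consists of near points. Now $(*)$ gives $v(\mu(\tau))\ge0$, a
contradiction. Thus $\|\gamma'\|_\infty\le N\lambda$ on $Y$, and
$\gamma$ extends continuously to the closure of $Y$ as a path of near
points in $h=t$. By $(*)$, $J_I$ does not vanish at its endpoint. So
$Y$ is also closed, and $Y=[0,1]$. By $(*)$ again, $\eta=\gamma(1)$
satisfies \eqref{eq-eta}.

\smallskip\noindent{\em Step 3. Passing to the limit.}
Let $F=K(\eta)$. The $N$ elements $t_i,\rho_j$ have independent values.
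So $F$ is algebraic over $K(t,\rho)$, and
$v(F^\times)\subset\Gamma_0\oplus\Gamma_1$. Since $\Gamma_1$ is convex
in this group, composing $v$ with the projection to $\Gamma_0$ gives a
valuation $w$ of $F$. Its ring is convex, so its residue field $\bar F$
is an ordered extension of $K$. Let $\bar x$ be the residue of $\eta$.

A nonzero polynomial in $\rho$ over $K$ has $w$-value zero, which
proves (1). Let $f$ occur in $\varphi$. If $f(\beta)\ne0$, then
$v(f(\eta))=0$, and $f(\beta)$, $f(\eta)$, $f(\bar x)$ have the same
sign. If $f(\beta)=0$, then $v(f(\eta))>0$. By \eqref{eq-max}, also
$w(f(\eta))>0$, so $f(\bar x)=0$. This proves (2).

For (4), the values $w(t^\alpha)$ are distinct. Among the $\alpha$ with
$\psi_\alpha\ne0$, take the one with $w(t^\alpha)$ least. Evaluating the
identity at $\eta$ and dividing by $t^\alpha$ gives
$w(\psi_\alpha(\eta))>0$.

\smallskip\noindent{\em Step 4. Compatibility with the derivations.}
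Let $D_i$ be the derivation of $F$ which extends $\delta_i$ and kills
$t$ and $\rho$. For a value of $p$ in $F$, put
\[ D_i^p=D_i+\sum_{j\notin I}
   \big(\ell_{ij}(\eta,p)-\delta_i\beta_j\big)
   \frac{\partial}{\partial\rho_j},\qquad
   E_{il}(p)=\ell_{il}(\eta,p)-D_i^p\eta_l\quad(l\in I). \]
Then $D_i^p$ extends $\delta_i$, kills $t$, and sends $\eta_j$ to
$\ell_{ij}(\eta,p)$ for $j\notin I$. Applying it to $h(\eta)=t$, we find
\[ (\delta_ih)(\eta,p)=
   \sum_{l\in I}\frac{\partial h}{\partial x_l}(\eta)\,E_{il}(p). \]
By \eqref{eq-sys}, the augmented matrix of the linear system
$E_{il}(p)=0$ is therefore $M_I(\eta)/J_I(\eta)$. Its entries have
nonnegative $v$-value. Indeed, each $\partial\eta_l/\partial\rho_j$ is a
ratio $\pm J_{I'}(\eta)/J_I(\eta)$, and $v(D_i\eta_l)\ge0$ by
Lemma~\ref{lm-val}.

Since $\ell_{ij}(\beta,\pi)=\delta_i\beta_j$, we have
$v(\ell_{ij}(\eta,\pi)-\delta_i\beta_j)>0$ for all $i,j$. By
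Lemma~\ref{lm-val}, the element
$D_i\eta_l-\delta_i\beta_l=D_i(\eta_l-\beta_l)$ also has positive value.
Hence $v(E_{il}(\pi))>0$, and the linear system is solvable in the
residue field of $v$.

By \eqref{eq-max}, every minor of $M_I(\eta)/J_I(\eta)$ has $v$-value in
$\Gamma_0\cup\{\infty\}$. So it vanishes in the residue field of $v$ if
and only if it vanishes in $\bar F$. The coefficient matrix thus has the
same rank in both residue fields, and so does the augmented matrix.
It follows that the system has a solution $\bar p$ in $\bar F$.

Lift $\bar p$ to a tuple $p$ in the ring of $w$. The $\rho_j$ are units
for $w$, so Lemma~\ref{lm-val} shows that $D_i^p$ does not decrease
$w$-values. It induces a derivation of $\bar F$ which extends $\delta_i$
and sends every $\bar x_j$ to $\ell_{ij}(\bar x,\bar p)$. This
proves~(3).
\end{proof}

\subsection{Equations for the limit}
We now construct finite lists of polynomials, independent of $a$, which
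contain equations for $\bar x$. We use the classical counting argument
for algebraic dependence, and a perturbation like that in Canny's
generalized characteristic polynomial \cite{canny}.

Let $d\ge1$ bound the degrees in $\varphi$. Passing from $h$ to $\CD(h)$
multiplies a degree bound by at most $mN^2$. So the members of test
sequences of length at most $N$ have degree at most
\[ D=d\,(mN^2)^N, \]
and they have order at most $r+N$ in $u$.

Fix $I$, an index $l\in I$, and a test sequence $h$ of length $|I|$.
Then $g=(x_l,z,h)$ is a tuple of $N+1$ polynomials. Put
\[ B=((N+1)D)^N+1,\qquad L=((N+1)DB)^N<B^{N+1}. \]
The $B^{N+1}$ products $g^\alpha$ with all $\alpha_i<B$ involve only the
$L$ monomials in $x$ whose exponents are all less than $(N+1)DB$. Select
$L+1$ of these exponents $\alpha$, and let $A$ be the $L\times(L+1)$
matrix over $\Z\{u\}$ whose columns are the coefficient vectors of the
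$g^\alpha$. Let $(A_\alpha(\lambda))$ be the vector of signed maximal
minors of $A+\lambda(\mathrm{Id}\,|\,0)$, where $\lambda$ is a new
variable. With further variables $H=(H_1,\ldots,H_{|I|})$, put
\[ \Psi=\sum_\alpha A_\alpha(\lambda)\,(x_l,z,H)^\alpha . \]

\begin{definition}
The list $\CL_{I,l}\subset\Z\{u\}[x_l,z]$ consists of the coefficients
of $\Psi$ as a polynomial in $\lambda$ and $H$, together with their
partial derivatives of all orders with respect to $x_l$, for all test
sequences $h$ of length $|I|$.
\end{definition}

\begin{lemma}\label{lm-list}
In the situation of Lemma~\ref{lm-limit}, for each $l\in I$ there is
$\psi\in\CL_{I,l}$ with $\psi(\bar x)=0$ and
$(\partial\psi/\partial x_l)(\bar x)\ne0$.
\end{lemma}

\begin{proof}
The vector $(A_\alpha(\lambda))$ lies in the kernel of
$A+\lambda(\mathrm{Id}\,|\,0)$. One of its entries is monic in $\lambda$
up to sign, so it remains nonzero at $u=a$. After this substitution,
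its lowest nonzero coefficient in $\lambda$ lies in the kernel of $A$.
This is an identity as in Lemma~\ref{lm-limit}(4). Hence some
coefficient of $\Psi$ is a nonzero element of $K[x_l,z]$ vanishing at
$\bar x$. It remains nonzero at $z=\bar z$, by Lemma~\ref{lm-limit}(1).
So $\bar x_l$ is a simple root of it or of one of its derivatives.
\end{proof}

For $\psi=(\psi_l)\in\prod_{l\in I}\CL_{I,l}$, let $Z_{I,\psi}(a)$ be the
set of all $z\in K^{N-|I|}$ such that
\begin{equation}\label{eq-crit}
 \exists x_I\,\exists p\ \Big[\varphi(a,x)\wedge\bigwedge_{l\in I}
 \Big(\psi_l=0\wedge\frac{\partial\psi_l}{\partial x_l}\ne0\wedge
 \bigwedge_{i=1}^m(\delta_i\psi_l)(x,p)=0\Big)\Big].
\end{equation}
Here $x$ and $p$ are algebraic variables, so this set is semialgebraic.
We can now state the main result of this section.

\begin{theorem}\label{th-crit}
The formula $\exists y\,\varphi(a,y)$ holds in $K$ if and only if some
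$Z_{I,\psi}(a)$ has nonempty interior.
\end{theorem}

\begin{proof}
A semialgebraic set over $K$ has nonempty interior if and only if its
extension to some real closed field contains a point whose coordinates
are algebraically independent over $K$. So the necessity follows from
Lemmas~\ref{lm-limit} and~\ref{lm-list}.

Conversely, let $(\bar x,\bar p)$ satisfy the bracket in
\eqref{eq-crit} in a real closed extension of $K$, with $\bar z$
algebraically independent. Then $K(\bar x)$ is algebraic over
$K(\bar z)$. So $\delta_i$ extends to a derivation
$K(\bar x)\to K(\bar x,\bar p)$ with
$\bar x_j\mapsto\ell_{ij}(\bar x,\bar p)$ for $j\notin I$. The
conditions on $\psi_l$ force
$\bar x_l\mapsto\ell_{il}(\bar x,\bar p)$ for $l\in I$ as well. Hence
the ideal of $(\bar x,\bar p)$ is a kernel of length $T_m+1$. By
Theorem~\ref{th-kernel}, $\varphi(a,y)$ has a solution in an ordered
$\Delta$-field extension of $K$. Since $K$ is closed, it has a solution
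in $K$.
\end{proof}

\section{Quantifier elimination and real analytic solutions}

\subsection{Complexity of the elimination}

\begin{proof}[Proof of Theorem~\ref{th-main1}]
First consider one block $\exists y\,\varphi(u,y)$. Now $n$ bounds the
total number of the variables $u,y$. By \eqref{eq-T}, we have
$N\le n(T_m+1)^m\le(3nr)^{4\,m!}$. The tuple $p$ has at most $mN$
entries, and \eqref{eq-crit} has order at most $r+N+1$ in $u$. So the
number of algebraic variables used below is at most
\[ \nu=n\binom{r+N+1+m}{m}+(m+3)N+2\le(3nr)^{O((m+1)!)}. \]

Each set $\CD(h)$ has at most $s+2^{O(mN)}$ elements. Hence the number
of test sequences of length at most $N$ is $s^{\nu^{O(1)}}$. The numbers
$D$, $B$ and $L$ satisfy a bound of the same form. The polynomials in
the lists $\CL_{I,l}$ arise from $\varphi$ by at most $N$ rounds of
differentiations and determinants of size at most $mN$, followed by
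the products $g^\alpha$, determinants of size $L$, and differentiations.
So their degrees, numbers of terms and coefficient lengths are
$s^{\nu^{O(1)}}$. They can be computed in $s^{\nu^{O(1)}}$ bit
operations, using a division-free algorithm for determinants
\cite{berkowitz}. The number of pairs $(I,\psi)$ is also
$s^{\nu^{O(1)}}$.

For each pair, the statement that $Z_{I,\psi}(u)$ contains a ball is a
formula of ordered fields with prefix $\exists\forall\exists$, whose free
variables are derivatives of $u$. Apply Theorem~\ref{th-bpr} to each of
these formulas and take the disjunction of the results. By
Theorem~\ref{th-crit}, this eliminates the block. The time is
$s^{\nu^{O(1)}}$, and the new order is at most $r+N+1$. A universal
block is treated by negation.

Now eliminate the blocks from the inside out. Let $r_i$ and $s_i$ be the
resulting bounds for the order and for the time, hence also the length,
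at the $i$-th block. There is $e=O((m+1)!)$, with $e\ge2$, such that
\[ 3nr_{i+1}\le(3nr_i)^e,\qquad s_{i+1}\le s_i^{(3nr_i)^e}. \]
Thus $3nr_i\le(3nr)^{e^i}$ and $s_q\le s^{(3nr)^{2e^q}}$, which gives
the stated bound. If $m=1$, then $N\le n(r+1)$, so $r_{i+1}\le4nr_i$.
In this case $s_q\le s^{(3nr)^{O(q^2)}}$.
\end{proof}

\subsection{Real analytic solutions}

\begin{proof}[Proof of Theorem~\ref{th-main2}]
Regard the coordinates $t_1,\ldots,t_m$ as additional unknowns. Add to
$\varphi$ the equations $\delta_it_i=1$ and $\delta_it_j=0$ for $i\ne j$,
and let $\Phi$ be the existential closure. By Theorem~\ref{th-main1},
$\Phi$ has the same truth value in all closed ordered $\Delta$-fields,
and this value can be computed within the stated time.

Suppose that $\varphi$ has a $C^\infty$ solution $y$ on an open set. The
ring of functions $\Q\{t,y\}$ is countable. By Baire's theorem, there is
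a point at which each of these functions is either nonzero or
identically zero nearby. The functions vanishing at this point form a
prime differential ideal, and evaluation orders its residue field. So
$\Phi$ holds in an ordered $\Delta$-field, and hence in a closed one.

Conversely, suppose that $\Phi$ holds. Let $P\subset\Q\{t,y\}$ be the
ideal of a solution, and let $k\ge r$ bound the order of a
characteristic set of $P$. By Tarski's transfer principle, there is a
real $k$-jet which satisfies the hypotheses of Theorem~\ref{th-riquier}
and gives the polynomials of $\varphi$ the same signs as that solution.
We obtain a real analytic zero of $P$. The polynomials of $\varphi$
lying in $P$ vanish on it identically, and the others keep their signs
near the origin. After a translation, the $t_j$ are the coordinate
functions. So $\varphi$ has a real analytic solution.
\end{proof}

\section{A lower bound for quantifier elimination}

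Let $K$ be a closed ordered $\Delta$-field. We write formulas for the
$\Delta$-field $E=K(\sqrt{-1})$. They will have bounded degree, so
separating real and imaginary parts turns them into formulas for $K$ of
comparable length. We use one derivation for each squaring of the
order, much as Mayr and Meyer use new variables to square degrees
\cite{mm}. The abbreviation by universal quantifiers is the one used in
\cite{dh}.

Since $K$ is closed, it contains $t_1,\ldots,t_m$ with $\delta_it_i=1$
and $\delta_it_j=0$ for $i\ne j$. Put $k_m=2$ and $k_{j-1}=k_j^2$. In
formulas, the $t_j$ and $k_j$ are variables, quantified existentially
at the front and subject to these equations. Let
\[ E_j=\{x\in E:\ \delta_ix=0\text{ for all }i>j\}. \]
The kernel of $\delta_j^k$ on $E_j$ consists of the polynomials in $t_j$
over $E_{j-1}$ of degree less than $k$.

\begin{lemma}\label{lm-power}
There are formulas $\Theta_j(c,x,y)$ of length polynomial in $m$, and
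positive integers $b_j$, such that for $i\le j$ and $x\in E_j$,
\[ \Theta_j(e_i,x,y)\iff y=b_j\,\delta_i^{k_j}x. \]
\end{lemma}

\begin{proof}
Let $\Theta_m$ be $y=\sum_ic_i\delta_i^2x$. Let $\Theta_{j-1}(c,x,y)$
say that there are $f,g,h\in E_j$ with
\begin{gather*}
 \Theta_j(e_j,f,0),\qquad \Theta_j(c,f,g),\qquad \Theta_j(e_j,h,y),\\
 h=x-f+t_jg,\qquad t_j\delta_jh=k_jh.
\end{gather*}
Let $c=e_i$ with $i<j$, and let $x\in E_{j-1}$. Write $k=k_j$ and
$A=b_j\delta_i^k$. The first two conditions say that
$f=\sum_{l<k}f_lt_j^l$ with $f_l\in E_{j-1}$, and that $g=Af$. The last
one says that $h$ has no term of degree less than $k$ in $t_j$. This
means $f_0=x$ and $f_l=Af_{l-1}$. So $f,g,h$ exist uniquely, and
$h=t_j^kA^kx$. The remaining condition is
$y=b_j^{k+1}k!\,\delta_i^{k^2}x$, as required.

To control the length, replace the three occurrences of $\Theta_j$ by
the statement that $\Theta_j(c',x',y')$ holds for every $(c',x',y')$
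equal to one of the three given tuples.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th-main3}]
Put $t=t_1$ and $k=k_1=2^{2^{m-1}}$. By Lemma~\ref{lm-power}, the
conditions $f\in E_1$ and $\Theta_1(e_1,\delta_1f,0)$ define the set $V$
of polynomials in $E_0[t]$ of degree at most $k$. For $f\in V$ and
$\alpha,\beta\in E_0$, the relation $f(\alpha)=\beta$ says that
$f-\beta=(t-\alpha)g$ for some $g\in V$. The polynomial $U=t^{k/2}$ is
the unique element of $V$ with $2t\,\delta_1U=kU$ and $U(1)=1$.

Hence a formula $\Phi(a)$ of length polynomial in $m$ says that there
are $f\in V$ and $\zeta\in E_0$ such that $U(\zeta)=-1$, $f(1)=a$, and
\[ f(\zeta\alpha)=f(\alpha)^2-2\quad
   \text{for all }\alpha\in E_0\text{ with }U(\alpha)^2=1. \]
Here $\zeta$ is a primitive $k$-th root of unity, and $\alpha$ runs over
its powers. By interpolation, $\Phi(a)$ holds exactly when $a$ is fixed
by the $k$-th iterate of $a\mapsto a^2-2$. These fixed points are the
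real algebraic numbers $2\cos\big(2\pi j/(2^k\pm1)\big)$, and there are
$2^k$ of them.

Restrict an equivalent quantifier-free formula to the constants of $K$,
which form a real closed field. It becomes a Boolean combination of
sign conditions on polynomials in one variable, and it defines a set of
$2^k$ points. Each of these points must be a root of one of the nonzero
polynomials. So the degrees add up to at least $2^k$.
\end{proof}

\section{Conclusion}

We have shown that quantifiers over closed ordered differential fields
can be eliminated in triply exponential time, and that this number of
exponentials is optimal when the number of derivations varies. With a
fixed number of derivations and quantifier blocks, the cost is singly
exponential, as it is for real closed fields. In particular, this is the
cost of deciding whether a system of differential equations and
inequalities has a real analytic solution somewhere.

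Two questions are left open. For fixed $m\ge2$ and arbitrarily many
blocks, our upper bound for the ordered theory is triply exponential,
while Theorem~\ref{th-main3} requires $m$ to grow. It is natural to ask
whether two exponentials suffice in this case. Also, the rationality
statement of Theorem~\ref{th-kernel} holds over any field of
characteristic zero, but Lemma~\ref{lm-limit} relies on semialgebraic
connectedness. A substitute for that lemma over the $p$-adic numbers
would be of interest.

\begin{thebibliography}{99}

\bibitem{bpr} S. Basu, R. Pollack, and M.-F. Roy, On the combinatorial
and algebraic complexity of quantifier elimination, {\em J. ACM} 43
(1996), 1002--1045.

\bibitem{berkowitz} S. J. Berkowitz, On computing the determinant in
small parallel time using a small number of processors, {\em Inform.
Process. Lett.} 18 (1984), 147--150.

\bibitem{binyamini} G. Binyamini, Bezout-type theorems for differential
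fields, {\em Compos. Math.} 153 (2017), 867--888.

\bibitem{bcr} J. Bochnak, M. Coste, and M.-F. Roy, {\em Real Algebraic
Geometry}, Springer, 1998.

\bibitem{canny} J. Canny, Generalised characteristic polynomials,
{\em J. Symbolic Comput.} 9 (1990), 241--250.

\bibitem{dh} J. H. Davenport and J. Heintz, Real quantifier elimination
is doubly exponential, {\em J. Symbolic Comput.} 5 (1988), 29--35.

\bibitem{dl} J. Denef and L. Lipshitz, Power series solutions of
algebraic differential equations, {\em Math. Ann.} 267 (1984), 213--238.

\bibitem{gly} X.-S. Gao, W. Li, and C.-M. Yuan, Intersection theory in
differential algebraic geometry: generic intersections and the
differential Chow form, {\em Trans. Amer. Math. Soc.} 365 (2013),
4575--4632.

\bibitem{grigoriev} D. Yu. Grigoriev, Complexity of quantifier
elimination in the theory of ordinary differentially closed fields,
{\em Zap. Nauchn. Sem. LOMI} 176 (1989), 53--67.

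\bibitem{gls} R. Gustavson and O. Le\'on S\'anchez, Effective bounds for
the consistency of differential equations, {\em J. Symbolic Comput.} 89
(2018), 41--72.

\bibitem{hp} E. Hrushovski and A. Pillay, Effective bounds for the
number of transcendental points on subvarieties of semi-abelian
varieties, {\em Amer. J. Math.} 122 (2000), 439--450.

\bibitem{lando} B. A. Lando, Jacobi's bound for the order of systems of
first order differential equations, {\em Trans. Amer. Math. Soc.} 152
(1970), 119--135.

\bibitem{lops} W. Li, A. Ovchinnikov, G. Pogudin, and T. Scanlon,
Algorithms yield upper bounds in differential algebra,
arXiv:2005.01608.

\bibitem{mm} E. W. Mayr and A. R. Meyer, The complexity of the word
problems for commutative semigroups and polynomial ideals, {\em Adv.
Math.} 46 (1982), 305--329.

\bibitem{pierce} D. Pierce, Fields with several commuting derivations,
{\em J. Symb. Log.} 79 (2014), 1--19.

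\bibitem{ritt} J. F. Ritt, {\em Differential Algebra}, Amer. Math. Soc.,
1950.

\bibitem{riviere} C. Rivi\`ere, The theory of closed ordered
differential fields with $m$ commuting derivations, {\em C. R. Math.
Acad. Sci. Paris} 343 (2006), 151--154.

\bibitem{singer} M. F. Singer, The model theory of ordered differential
fields, {\em J. Symb. Log.} 43 (1978), 82--91.

\bibitem{tressl} M. Tressl, The uniform companion for large differential
fields of characteristic 0, {\em Trans. Amer. Math. Soc.} 357 (2005),
3933--3951.

\end{thebibliography}

\end{document}
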